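\documentclass[a4paper]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
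\newcommand{\HH}{\mathbb{H}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\debar}{\overline{\partial}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{The McLean--Voisin theorem for coisotropic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact K\"ahler algebraically coisotropic submanifold of a holomorphic symplectic manifold has unobstructed deformations, governed by a homotopy abelian differential graded Lie algebra. It survives a symplectic deformation of the ambient manifold, as a coisotropic submanifold, exactly when one cohomology class vanishes. For an irreducible symplectic manifold this condition defines a linear section of the period domain. Without the assumption on the characteristic leaves, both unobstructedness and stability fail. Murphy's law holds for the smooth coisotropic submanifolds of a fixed irreducible symplectic tenfold, and a smooth coisotropic submanifold need not deform along a family in which its class remains algebraic.
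\end{abstract}

\maketitle

\section{Introduction}

A compact K\"ahler Lagrangian submanifold $Z$ of a holomorphic symplectic manifold $(X,\sigma)$ has a very simple deformation theory. By the work of McLean and Voisin \cite{mclean,voisin}, its embedded deformations are unobstructed. If $X$ is irreducible symplectic, Voisin also proved that $Z$ deforms along the whole Hodge locus of its class, and that this locus is a linear section of the period domain.

This paper studies the same two questions for coisotropic submanifolds. Let $2n$ be the dimension of $X$, let $c$ be the codimension of $Z$, and put $m=n-c$. Then $Z$ is coisotropic when $\sigma^{m+1}|_Z=0$, and the kernel of $\sigma|_Z$ is a foliation of rank $c$, the characteristic foliation. One says that $Z$ is algebraically coisotropic when all the leaves are compact. Subvarieties with algebraic characteristic leaves are central to Voisin's conjectures on Chow groups \cite{voisin2}.

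Bandiera and Manetti \cite{BM} constructed a differential graded Lie algebra (DGLA) governing the coisotropic deformations of $Z$. They showed that the deformations coming from holomorphic $1$-forms through the anchor map are unobstructed. This gives the smoothness of the Hilbert functor when the anchor map is surjective on global sections, and leaves open both when this happens and what happens otherwise. For stability, Hassett and Tschinkel \cite[Theorem~4.1]{HT} and Lehn and Pacienza \cite{LP} deform a single isotropic leaf, under hypotheses which include the vanishing of its irregularity. Normal crossing Lagrangians are treated in \cite{lehn}.

In the first part of the paper we settle both questions for every compact K\"ahler algebraically coisotropic submanifold, with no condition on the geometry of the leaves. The main point is that the anchor map
\[ H^q(Z,\Omega^p_Z)\to H^q(Z,{\textstyle\bigwedge}^p\sN_{Z|X}) \]
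is surjective for all $p,q$, while contraction with $\sigma^{m+1}$ is injective on the cohomology of the normal sheaf. It follows that the DGLA of \cite{BM} is homotopy abelian. It also follows that $Z$ extends coisotropically to a deformation $(X_t,\sigma_t)$ if and only if
\[ [\sigma_t]^{m+1}|_Z=0\quad\text{in }H^{2m+2}(Z,\C), \]
and this criterion holds over every Artin base (Theorem~\ref{thm.main}). When $X$ is irreducible symplectic, this equation of degree $m+1$ defines a smooth linear section of the period domain (Theorem~\ref{thm.linear}). For $m=0$ we recover the results of McLean and Voisin.

The differentiable theory behaves differently. There a coisotropic submanifold with compact leaves can be obstructed \cite{zambon}, and smoothness is restored by allowing only the deformations whose leaves still form a fibration \cite{ruan}.

The proof combines two classical tools. The first is the principle, used by Voisin and Ran \cite{voisin,ran}, that a closed form vanishing on $Z$ annihilates obstructions. The second is the Bochner formula for variations of Hodge structure, which we apply on the leaf space, a Ricci-flat orbifold. The geometry of the leaf space was used by Amerik and Campana \cite{AC}, in the projective case, to prove that the family of leaves is isotrivial when the leaves have good minimal models. We need only the constancy of their Hodge structures, and this holds unconditionally.

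In the second part we show that the hypothesis on the leaves cannot be dropped. The inverse image of a submanifold under a Lagrangian fibration is coisotropic, as observed for instance in \cite{AC}. Computing its deformations, we find obstructed coisotropic submanifolds in every codimension $2\le c\le n-1$, and we transfer Vakil's version of Murphy's law \cite{vakil} to a fixed irreducible symplectic tenfold (Corollary~\ref{cor.murphy}). Finally, we construct a coisotropic submanifold of a manifold of generalized Kummer type which does not deform along the Hodge locus of its class (Theorem~\ref{thm.unstable}). In all these examples the characteristic foliation has nonconstant meromorphic first integrals. We do not know whether such behaviour can occur when the general leaf is Zariski dense.

\bigskip
\section{Review of coisotropic deformations and the anchor map}

Let $(X,\sigma)$ be a holomorphic symplectic manifold of dimension $2n$, not necessarily compact or K\"ahler. Let $Z\subset X$ be a compact connected coisotropic submanifold of codimension $c\ge1$, and let $m=n-c$. We denote by $\sF=\Theta_Z^{\perp}\subset\Theta_Z$ the characteristic foliation and by $\sC\subset\Omega^1_Z$ its conormal bundle, and we put $\Omega^p_{\sF}=\bigwedge^p\sF^{\vee}$. The bundle $\sC$ has rank $2m$, and $\sigma^m|_Z$ trivializes its determinant.

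The powers of $\sC$ define a decreasing filtration
\begin{equation}\label{eq.filtration}
G^a\Omega^r_Z={\textstyle\bigwedge}^a\sC\wedge\Omega_Z^{r-a},\qquad
G^a\Omega^r_Z/G^{a+1}\Omega^r_Z={\textstyle\bigwedge}^a\sC\otimes\Omega_{\sF}^{r-a}.
\end{equation}
The normal sheaf occurs at both ends of this filtration. The map $\nu\mapsto(\bi_\nu\sigma)|_{\sF}$ identifies $\sN_{Z|X}$ with $\Omega^1_{\sF}$. Up to sign, the anchor map $\pi^{\#}\colon\Omega^p_Z\to\bigwedge^p\sN_{Z|X}$ of the Poisson bivector $\pi=\sigma^{-1}$ is then the projection onto $G^0/G^1$. At the other end, the map
\begin{equation}\label{eq.s}
s\colon\sN_{Z|X}\to\Omega_Z^{2m+1},\qquad
s(\nu)=(\bi_\nu\sigma^{m+1})|_Z=(m+1)(\bi_\nu\sigma\wedge\sigma^m)|_Z,
\end{equation}
is an isomorphism onto the last nonzero step $G^{2m}\Omega_Z^{2m+1}$.

Let $\Art_{\C}$ be the category of local Artin $\C$-algebras with residue field $\C$. We write $\Hilb_{Z|X}$ for the functor of embedded deformations of $Z$, and $\Hilb^{co}_{Z|X}$ for the subfunctor of deformations whose ideal is closed under the Poisson bracket. A DGLA is homotopy abelian if it is quasi-isomorphic to one with zero bracket. In that case its deformation functor is unobstructed.

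\begin{theorem}[{\cite[Sections 5 and 6]{BM}}]\label{thm.BM}
Assume that $Z$ is K\"ahler. For $k=0,1$ there is a morphism of DGLAs $J_k\to K_k$, with $J_k$ homotopy abelian, which induces in cohomology the anchor map
\[ \HH^*(Z,\Omega_Z^{\ge k})\to\HH^*(Z,{\textstyle\bigwedge}^{\ge k}\sN_{Z|X}). \]
The deformation functor of $K_1$ is $\Hilb^{co}_{Z|X}$.
\end{theorem}

Here $\bigwedge^*\sN_{Z|X}$ carries the differential induced by $[\pi,\cdot\,]$. To obtain $K_k$, one takes the homotopy fiber of the inclusion into $\bigwedge^{\ge k}\Theta_X[1]$ of the polyvector fields with zero image in $\bigwedge^*\sN_{Z|X}$, and totalizes it over a Stein covering. We shall also use the following criterion \cite[Proposition~2.2]{BM}: if a morphism of DGLAs is surjective in cohomology and its source is homotopy abelian, then so is its target.

A \emph{symplectic deformation} of $(X,\sigma)$ over $A\in\Art_{\C}$ is a deformation $\sX$ of $X$ together with a closed relative $2$-form $\sigma_A$ extending $\sigma$. By the relative Poincar\'e lemma, $\Omega^*_{\sX/A}$ is a resolution of the constant sheaf $A$. Thus $\sigma_A$ has a class $[\sigma_A]\in H^2(X,A)$.

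\begin{lemma}\label{lem.coisotropic}
Let $(\sX,\sigma_A)$ be a symplectic deformation. A deformation $\sZ\subset\sX$ of $Z$ is coisotropic if and only if $\sigma_A^{m+1}|_{\sZ}=0$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_c$ be local equations of $\sZ$ and let $\alpha=dg_1\wedge\dots\wedge dg_c$. The form $\sigma_A^{m+1}$ restricts to zero if and only if $\alpha\wedge\sigma_A^{n-c+1}=0$ in $\Omega^*_{\sX/A}\otimes\Oh_{\sZ}$. By the Lefschetz decomposition, written in a symplectic frame, this is equivalent to the vanishing of the contraction of $\alpha$ with $\sigma_A^{-1}$. The coefficients of this contraction are, up to sign, the brackets $\{g_i,g_j\}$.
\end{proof}

\bigskip
\section{Semiregularity and the symplectic form}

\begin{definition}
We say that $Z$ is \emph{$\sigma$-semiregular} if the map
\[ s\colon H^1(Z,\sN_{Z|X})\to H^1(Z,\Omega_Z^{2m+1}) \]
induced by \eqref{eq.s} is injective.
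\end{definition}

Lagrangian submanifolds and hypersurfaces are $\sigma$-semiregular, because for them \eqref{eq.s} is an isomorphism. The next proposition is a form of the principle of \cite{voisin,ran}. We include a proof, since we need it for a variable and possibly noncompact ambient manifold.

\begin{proposition}\label{prop.obstruction}
Assume that $Z$ is K\"ahler. Let $0\to I\to A\to A'\to0$ be a small extension in $\Art_{\C}$, and let $(\sX,\sigma_A)$ be a symplectic deformation over $A$ such that
\begin{equation}\label{eq.period}
[\sigma_A]^{m+1}|_Z=0\quad\text{in }H^{2m+2}(Z,A).
\end{equation}
Let $\sZ'$ be a coisotropic deformation of $Z$ in $\sX\otimes_AA'$. Then $s$ annihilates the obstruction in $H^1(Z,\sN_{Z|X})\otimes I$ to lifting $\sZ'$ to $\sX$, and every lifting is coisotropic.
\end{proposition}

\begin{proof}
On the topological space $Z$, consider the complex of sheaves
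\[ \sI^*=\ker\bigl(\Omega^*_{\sX/A}\to\Omega^*_{\sZ'/A'}\bigr), \]
which is a resolution of the constant sheaf $I$. By Lemma~\ref{lem.coisotropic}, $\psi=\sigma_A^{m+1}$ is a closed global section of $\sI^{2m+2}$. Its class in $H^{2m+2}(Z,I)$ is zero, by \eqref{eq.period} and the injectivity of $H^*(Z,I)\to H^*(Z,A)$.

For $\eta\in\sI^p$, let $\bar\eta\in\Omega^p_X$ be its reduction modulo the maximal ideal of $A$. Since $\bar\eta|_Z=0$, every local section $\nu$ of $\sN_{Z|X}\otimes I$ defines an operator
\[ \iota_\nu\colon\sI^p\to\Omega_Z^{p-1}\otimes I,\qquad\iota_\nu(\eta)=(\bi_\nu\bar\eta)|_Z. \]
The same formula makes sense for differentiable $\nu$, with values in $\sA^*_Z\otimes I$, where $\sA^*_Z$ is the complex of differentiable forms. Note that $\iota_\nu(\psi)=s(\nu)$.

Choose liftings $\sZ_i$ of $\sZ'$ on the open sets of a covering of $Z$. Restriction to $\sZ_i$ gives morphisms of complexes
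\[ r_i\colon\sI^*\to\ker\bigl(\Omega^*_{\sZ_i/A}\to\Omega^*_{\sZ'/A'}\bigr)=\Omega^*_Z\otimes I. \]
The obstruction is the class of the cocycle $\nu_{ij}$ defined by $\nu_{ij}(\bar g)=r_j(g)-r_i(g)$ for $g\in\sI^0$. We claim that
\begin{equation}\label{eq.cartan}
r_j-r_i=d\,\iota_{\nu_{ij}}+\iota_{\nu_{ij}}d .
\end{equation}
Indeed, for $g\in\sI^0$ and $\alpha\in\Omega^*_{\sX/A}$, both sides send $g\alpha$ to $\nu_{ij}(\bar g)\,\bar\alpha|_Z$. Both sides commute with $d$, and the forms $g\alpha$ and their differentials span $\sI^*$.

Choose differentiable sections $\nu_i$ with $\nu_j-\nu_i=\nu_{ij}$. By \eqref{eq.cartan}, the maps $r_i-d\,\iota_{\nu_i}-\iota_{\nu_i}d$ glue to a morphism of complexes $R\colon\sI^*\to\sA^*_Z\otimes I$, which is the identity on the constant sheaf $I$. Therefore
\[ R(\psi)=r_i(\psi)-d\,s(\nu_i) \]
is an exact form. It has components only of types $(2m+2,0)$ and $(2m+1,1)$. Since the Hodge to de Rham spectral sequence of $Z$ degenerates at $E_1$, the second component $-\debar s(\nu_i)$ has zero Dolbeault class. Up to sign, this class is the image of the obstruction under $s$.

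If a global lifting $\sZ$ is given, we may take $\sZ_i=\sZ$ and $\nu_i=0$. Then $R(\psi)=\psi|_{\sZ}$ is an exact holomorphic form on $Z$ with coefficients in $I$, so it vanishes. By Lemma~\ref{lem.coisotropic}, $\sZ$ is coisotropic.
\end{proof}

\begin{theorem}\label{thm.semiregular}
Assume that $Z$ is K\"ahler, and let $(\sX,\sigma_A)$ be a symplectic deformation of $(X,\sigma)$.
\begin{enumerate}
\item A deformation of $Z$ in $\sX$ is coisotropic if and only if \eqref{eq.period} holds. In particular $\Hilb^{co}_{Z|X}=\Hilb_{Z|X}$.
\item If $Z$ is $\sigma$-semiregular and \eqref{eq.period} holds, then for every surjection $A\to A'$ in $\Art_{\C}$, every deformation of $Z$ in $\sX\otimes_AA'$ lifts to $\sX$. In particular $\Hilb_{Z|X}$ is unobstructed.
\end{enumerate}
\end{theorem}

\begin{proof}
The necessity of \eqref{eq.period} follows from Lemma~\ref{lem.coisotropic}. The other assertions follow from Proposition~\ref{prop.obstruction} by induction on the length of $A$.
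\end{proof}

\bigskip
\section{Hodge theory of the characteristic fibration}\label{sec.hodge}

In this section $Z$ is compact K\"ahler and all the leaves of $\sF$ are compact. The holonomy groups are then finite \cite{EMS}. By Reeb stability, each leaf has a saturated neighbourhood with a finite unramified Galois cover on which $\sF$ is the relative tangent bundle of a proper submersion with connected fibers. The bases of these submersions, with the actions of the Galois groups, are the charts of a compact complex orbifold $Y$ of dimension $2m$; cf.\ \cite[Section~2]{AC}. We obtain a proper submersion of orbifolds
\[ f\colon Z\to Y,\qquad\sC=f^*\Omega^1_Y. \]
All sheaves on $Y$, including direct images, are understood in the orbifold sense. Taking invariants of a finite group is exact, so the usual Leray spectral sequences are available. For Hodge theory on orbifolds we refer to \cite{baily}.

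The closed form $\sigma|_Z$ descends to a symplectic form on $Y$, and so $\Omega_Y^{2m}$ is trivial. If $\omega$ is a K\"ahler form on $Z$, the fiber integral of $\omega^{c+1}$ is a K\"ahler form on $Y$. By the orbifold version of Yau's theorem \cite{campana}, $Y$ has a Ricci-flat K\"ahler metric.

\begin{lemma}\label{lem.unitary}
There are unitary local systems $V^{p,q}$ on $Y$ such that
\[ R^kf_*\C=\bigoplus_{p+q=k}V^{p,q},\qquad R^qf_*\Omega^p_{\sF}\cong V^{p,q}\otimes\Oh_Y. \]
\end{lemma}

\begin{proof}
This is the standard Bochner argument. The Lefschetz decomposition with respect to $\omega$ makes $R^kf_*\C$ a polarized real variation of Hodge structure. Let $\sE=\bigoplus_{p+q=k}R^qf_*\Omega^p_{\sF}$ be its graded bundle, with the Hodge metric, and let $\theta\in H^0(Y,\End(\sE)\otimes\Omega^1_Y)$ be the Higgs field.

In a unitary coframe for the Ricci-flat metric, the components $\theta_a$ of $\theta$ are commuting nilpotent endomorphisms. By Griffiths' curvature formula (see \cite{simpson}), the mean curvature of $\sE$ is $\kappa=\sum_a[\theta_a^*,\theta_a]$. The mean curvature of $\Omega^1_Y$ is zero. Bochner's identity for the holomorphic section $\theta$ therefore reads
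\[ \int_Y|\nabla\theta|^2=\int_Y\sum_b\langle[\kappa,\theta_b],\theta_b\rangle
=\int_Y\sum_{a,b}\Bigl(|[\theta_a,\theta_b]|^2-|[\theta_a^*,\theta_b]|^2\Bigr). \]
Since $[\theta_a,\theta_b]=0$, we get $[\theta_a^*,\theta_b]=0$. Each $\theta_a$ is thus normal and nilpotent, hence zero.

Consequently the Hodge filtration is flat, and so is its conjugate. The summands of the Hodge decomposition are then local systems, and the Hodge metric on them is flat.
\end{proof}

\begin{theorem}\label{thm.degeneration}
For all $a,q,r$, the map $H^q(Z,G^a\Omega^r_Z)\to H^q(Z,\Omega^r_Z)$ is injective. In particular $Z$ is $\sigma$-semiregular, and the anchor maps
\[ \pi^{\#}\colon H^q(Z,\Omega^p_Z)\to H^q(Z,{\textstyle\bigwedge}^p\sN_{Z|X}) \]
are surjective for all $p,q$.
\end{theorem}

\begin{proof}
Write $h$ for the total dimension of cohomology. We have
\begin{align*}
h(Z,\C)=\sum_rh(Z,\Omega^r_Z)
&\le\sum_{a,p}h(Z,f^*\Omega^a_Y\otimes\Omega^p_{\sF})\\
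&\le\sum_{a,p,q}h(Y,\Omega^a_Y\otimes V^{p,q})\\
&=\sum_kh(Y,R^kf_*\C)=h(Z,\C).
\end{align*}
The first inequality comes from the filtration \eqref{eq.filtration}. The second comes from the Leray spectral sequence and Lemma~\ref{lem.unitary}. The following equality is the Hodge decomposition on $Y$ with unitary coefficients. The last one is the degeneration of the Leray spectral sequence of $\C$, which follows from the hard Lefschetz theorem on the fibers by Deligne's criterion \cite{deligne}.

Hence the first inequality is an equality. This means that the spectral sequence of each filtered sheaf $\Omega^r_Z$ degenerates at $E_1$, which is the first assertion. The case $a=2m$, $r=2m+1$ gives $\sigma$-semiregularity. The case $a=1$, with the long exact sequence of $G^1\Omega^p_Z\subset\Omega^p_Z$, gives the surjectivity of the anchor maps.
\end{proof}

\begin{theorem}\label{thm.main}
Let $Z$ be a compact K\"ahler algebraically coisotropic submanifold of a holomorphic symplectic manifold $(X,\sigma)$, with leaf space $Y$.
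\begin{enumerate}
\item The DGLAs $K_0$ and $K_1$ are homotopy abelian.
\item The Douady space of $X$ is smooth at $Z$, of dimension $h^{1,0}(Z)-h^{1,0}(Y)$, and $\Hilb^{co}_{Z|X}=\Hilb_{Z|X}$.
\item The submanifold $Z$ has a coisotropic extension to a symplectic deformation $(\sX,\sigma_A)$ if and only if $[\sigma_A]^{m+1}|_Z=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Filter the complexes $\Omega_Z^{\ge k}$ and $\bigwedge^{\ge k}\sN_{Z|X}$ by degree. The spectral sequence of the first degenerates at $E_1$, and by Theorem~\ref{thm.degeneration} the anchor map is surjective on $E_1$. Hence the spectral sequence of the second degenerates too, and the anchor map is surjective in hypercohomology. Item (1) now follows from Theorem~\ref{thm.BM} and the criterion recalled after it.

Theorem~\ref{thm.degeneration} also gives the exact sequence
\[ 0\to H^0(Y,\Omega^1_Y)\to H^0(Z,\Omega^1_Z)\to H^0(Z,\sN_{Z|X})\to0. \]
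Items (2) and (3) follow from this sequence and Theorem~\ref{thm.semiregular}.
\end{proof}

\bigskip
\section{Deformations of irreducible symplectic manifolds}

Let now $X$ be irreducible symplectic, that is, compact K\"ahler and simply connected with $H^0(X,\Omega^2_X)=\C\sigma$. We use the following facts from \cite{beauville}. The algebra of holomorphic forms on $X$ is generated by $\sigma$. Let $q_X$ be the Beauville--Bogomolov form, and normalize $\sigma$ so that $q_X(\sigma,\bar\sigma)=1$. Then the Kuranishi space $\Def(X)$ is identified with the germ $(H^{1,1}(X),0)$, in such a way that the fiber over $u$ has a symplectic form of class
\[ \sigma(u)=\sigma+u-\tfrac12q_X(u,u)\,\bar\sigma. \]
A linear subspace $U\subset H^{1,1}(X)$ corresponds to the intersection of the period domain with $\proj(\C\sigma\oplus U\oplus\C\bar\sigma)$.

We denote by $\Def(X,Z)$ the germ at $Z$ of the relative Douady space of the Kuranishi family. Recall also that, for a deformation of a compact K\"ahler manifold over $A\in\Art_{\C}$, the Hodge filtration on cohomology with coefficients in $A$ has free graded pieces. These are the cohomology groups of the sheaves of relative forms, and they commute with base change \cite[Section~5]{deligne}.

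\begin{lemma}\label{lem.automatic}
If $X$ is irreducible symplectic, every deformation $\sZ$ of $Z$ in a symplectic deformation $(\sX,\sigma_A)$ is coisotropic.
\end{lemma}

\begin{proof}
Let $k=2m+2$, and let $\rho\colon H^k(X,\C)\to H^k(Z,\C)$ be the restriction map. The map $\rho_A=\rho\otimes A$ respects the Hodge filtrations of $\sX$ and $\sZ$. Denoting length by $\ell$, we have
\[ \ell(\coker\rho_A)\le\sum_p\ell(\coker\operatorname{gr}^p\rho_A)
\le\ell(A)\sum_p\dim\coker\operatorname{gr}^p\rho . \]
Both ends are equal to $\ell(A)\dim\coker\rho$, because $\rho$ is a morphism of Hodge structures. So the second inequality is an equality term by term. Since $H^{k,0}(X)=\C\sigma^{m+1}$, we have $\operatorname{gr}^k\rho=0$, and therefore $\operatorname{gr}^k\rho_A=0$. Thus $\sigma_A^{m+1}|_{\sZ}=0$.
\end{proof}

\begin{theorem}\label{thm.linear}
Let $Z$ be an algebraically coisotropic submanifold of an irreducible symplectic manifold $X$, or more generally a $\sigma$-semiregular coisotropic submanifold. Put
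\[ U_Z=\{u\in H^{1,1}(X)\mid(\sigma^m u)|_Z=0\text{ in }H^{2m+2}(Z,\C)\}. \]
Then $\Def(X,Z)$ is smooth, and the map $\Def(X,Z)\to\Def(X)$ is a submersion onto the linear germ $(U_Z,0)$.
\end{theorem}

\begin{proof}
Let $D\subset\Def(X)$ be the analytic subspace, possibly nonreduced, defined by $\sigma(u)^{m+1}|_Z=0$. By Lemma~\ref{lem.automatic} and Theorem~\ref{thm.semiregular}, the map $\Def(X,Z)\to\Def(X)$ factors through a smooth morphism onto $D$. The Zariski tangent space of $D$ is $U_Z$. It is therefore enough to show that $D$ contains $(U_Z,0)$.

Let $W$ be the kernel of the morphism of Hodge structures
\[ \varphi\colon\Sym^{m+1}H^2(X,\C)\to H^{2m+2}(Z,\C) \]
given by cup product and restriction. Fix $u\in U_Z$. Let $\delta$ be the derivation of $\Sym^*H^2(X,\C)$ defined by
\[ \delta\sigma=u,\qquad\delta v=-q_X(u,v)\,\bar\sigma\quad(v\in H^{1,1}(X)),\qquad\delta\bar\sigma=0. \]
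It has type $(-1,1)$, and $e^{\delta}\sigma=\sigma(u)$. The first order deformation of $X$ in the direction $u$ has Hodge filtration $(1+\epsilon\delta)F^*$ on $H^2(X,\C[\epsilon])$, and hence on its symmetric powers.

Since $u$ is tangent to $D$, the submanifold $Z$ extends to this first order deformation. Let $F^*_\epsilon$ be the resulting Hodge filtration on $H^{2m+2}(Z,\C[\epsilon])$. If $x\in W$ has type $(p,q)$, then
\[ \epsilon\,\varphi(\delta x)=\varphi\bigl((1+\epsilon\delta)x\bigr)\in F^p_\epsilon. \]
As $F^p_\epsilon$ is a direct summand, this implies $\varphi(\delta x)\in F^p$. But $\varphi(\delta x)$ has type $(p-1,q+1)$, so it is zero. Thus $\delta W\subset W$. Since $\sigma^{m+1}\in W$, we conclude that $\sigma(u)^{m+1}=e^{\delta}(\sigma^{m+1})\in W$.
\end{proof}

When the leaves have no irregularity, the condition can be checked on a single leaf; compare \cite{HT,LP}.

\begin{corollary}
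Let $Z\subset X$ be algebraically coisotropic with general leaf $\Lambda$, and assume that $b_1(\Lambda)=0$ or that $Z$ is Lagrangian. Then $U_Z$ is the kernel of $H^{1,1}(X)\to H^2(\Lambda,\C)$, and its codimension is the rank of $H^2(X,\Q)\to H^2(\Lambda,\Q)$.
\end{corollary}

\begin{proof}
By $\sigma$-semiregularity, $u\in U_Z$ if and only if the image of $u$ in $H^1(Z,\Omega^1_{\sF})$ is zero. In both cases $H^1(Y,f_*\Omega^1_{\sF})=0$, so this group injects into $H^0(Y,R^1f_*\Omega^1_{\sF})$. A section of the latter bundle defined by $u$ is flat, and hence vanishes exactly when $u|_\Lambda=0$. Finally, $\sigma$ and $\bar\sigma$ restrict to zero on $\Lambda$.
\end{proof}

\bigskip
\section{Coisotropic submanifolds induced by Lagrangian fibrations}

We now allow noncompact leaves. By a Lagrangian fibration we mean a proper surjective holomorphic map $p\colon X\to Q$ onto a complex manifold, with connected fibers and with Lagrangian general fiber. Functions pulled back from $Q$ Poisson commute. Hence $p^{-1}(B)$ is a coisotropic submanifold whenever $B\subset Q$ is a submanifold transversal to $p$.

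\begin{lemma}\label{lem.pullback}
Let $p\colon M\to Q$ be a proper surjective holomorphic map of complex manifolds with connected fibers. Let $B\subset Q$ be a compact connected submanifold transversal to $p$, and let $Z=p^{-1}(B)$.
\begin{enumerate}
\item Inverse image gives an isomorphism $\Hilb_{B|Q}\cong\Hilb_{Z|M}$.
\item If $\sM\to\sQ$ is a first order deformation of $p$, then $Z$ extends to $\sM$ if and only if $B$ extends to $\sQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
By transversality, local equations of $B$ pull back to equations of $Z$ with independent differentials. Therefore $\sN_{Z|M}=p^*\sN_{B|Q}$, and the inverse image of a local deformation of $B$ is a local deformation of $Z$. In particular, obstruction cocycles pull back to obstruction cocycles.

The map $Z\to B$ is a proper surjection of manifolds with connected fibers, so $p_*\Oh_Z=\Oh_B$. By the Leray spectral sequence, $H^i(B,\sN_{B|Q})\to H^i(Z,\sN_{Z|M})$ is bijective for $i=0$ and injective for $i=1$. This proves (2). It also shows that the morphism in (1) is smooth and bijective on tangent spaces. Both functors are prorepresentable, so it is an isomorphism.
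\end{proof}

\begin{theorem}\label{thm.universal}
Let $p\colon X\to\proj^n$ be a Lagrangian fibration of a compact K\"ahler symplectic manifold. For every connected closed submanifold $B\subsetneq\proj^n$ there is a coisotropic submanifold $Z\subset X$ of the same codimension such that
\[ \Hilb^{co}_{Z|X}=\Hilb_{Z|X}\cong\Hilb_{B|\proj^n}. \]
\end{theorem}

\begin{proof}
The group $\mathrm{PGL}_{n+1}$ acts transitively on $\proj^n$. By the transversality theorem, a general translate $gB$ is transversal to $p$, including along the singular fibers. Take $Z=p^{-1}(gB)$, and apply Lemma~\ref{lem.pullback} and Theorem~\ref{thm.semiregular}(1).
\end{proof}

The theorem applies, for instance, to the Hilbert scheme of $n$ points of a projective elliptic K3 surface.

\begin{corollary}\label{cor.murphy}
\leavevmode
\begin{enumerate}
\item Let $X$ be an irreducible symplectic tenfold with a Lagrangian fibration over $\proj^5$. Up to smooth factors, every complex singularity defined by polynomials over $\Q$ occurs on the Douady space of $X$ at a smooth coisotropic sevenfold.
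\item A symplectic manifold of dimension $2n$ containing an obstructed compact K\"ahler coisotropic submanifold of codimension $c$ exists if and only if $2\le c\le n-1$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite[Theorem~1.1]{vakil}, every such singularity occurs, up to smooth factors, on the Hilbert scheme of smooth surfaces in $\proj^5$. This gives (1).

For $c=1$ and $c=n$ the submanifold is $\sigma$-semiregular, hence unobstructed. Mumford's obstructed space curve \cite{mumford} gives an obstructed coisotropic submanifold $Z$ of codimension $2$ in a projective symplectic sixfold $X$. Let $C$ be a smooth curve on a projective K3 surface $\Sigma$. For $2\le c\le n-1$, the product
\[ Z\times C^{c-2}\times\Sigma^{n-1-c}\subset X\times\Sigma^{n-3} \]
is coisotropic of codimension $c$. It is obstructed, because $H^1(Z,\sN_{Z|X})$ injects into the first cohomology group of its normal sheaf, compatibly with obstructions.
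\end{proof}

\begin{example}
Condition \eqref{eq.period} alone does not imply that $Z$ deforms. Let $C$ be a curve of genus $g\ge4$, embedded in its Jacobian $J$. Take
\[ X=J\times J,\qquad\sigma=\sum dz_i\wedge dw_i,\qquad Z=C\times J, \]
so that $m=1$. Deform $J$ as a principally polarized abelian variety $J_\tau$, and give $J_\tau\times J_\tau$ the form $\sigma_\tau$ defined by the same formula. By Poincar\'e's formula, $[C]$ is a multiple of a power of the polarization, so it pairs to zero with every holomorphic $2$-form on $J_\tau$. Hence $[\sigma_\tau]^2|_Z=0$ for all $\tau$.

By Lemma~\ref{lem.pullback}, however, $Z$ deforms to first order only if $C$ does, and then the deformation of $J$ is a Jacobian. These directions span a space of dimension at most $3g-3<g(g+1)/2$.
\end{example}

\bigskip
\section{Failure of stability along the Hodge locus}

The last example uses the fact that the base of the fibration has moduli. To reproduce this in an irreducible symplectic manifold, we pass through a projective bundle over a symplectic manifold which maps onto an elliptic curve.

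\begin{theorem}\label{thm.unstable}
For every $d\ge6$ there exist a smooth family $\sX\to\Delta$ of projective irreducible symplectic manifolds of generalized Kummer type and of dimension $4d$ over a disc, and a coisotropic submanifold $Z\subset X_0$, such that:
\begin{enumerate}
\item the class $[Z]$ is algebraic on every fiber $X_t$;
\item $Z$ does not extend to the first order neighbourhood of $X_0$ in $\sX$.
\end{enumerate}
\end{theorem}

The rest of the section contains the construction and the proof. Let $B$ be the Cartwright--Steger surface, a smooth compact quotient of the $2$-ball with irregularity one \cite{CKY}. We use only two of its properties: it has a surjective morphism $g\colon B\to E'$ onto an elliptic curve, and $H^1(B,\Theta_B)=0$ by Calabi--Vesentini rigidity \cite{CV}.

Put $k=d+1$. Choose an elliptic curve $E$ not isogenous to $E'$, and let $\Gamma\subset E\times E'$ be the graph of an isomorphism $E[k]\to E'[k]$ preserving the Weil pairings. Consider the abelian surface
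\[ S=(E\times E')/\Gamma. \]
It contains $E$, and $S/E=E'/E'[k]\cong E'$. On $\Gamma$, the commutator pairing of a product line bundle of bidegree $(k,dk)$ is the $(1+d)$-th power of the Weil pairing, hence trivial. This line bundle therefore descends to an ample line bundle on $S$. If $h$ is its class and $e=[E]$, then
\[ e^2=0,\qquad e\cdot h=k,\qquad h^2=2d. \]

\begin{lemma}\label{lem.curves}
Every curve on $S$ of class $e$ or $h$ is integral, and every line bundle of class $h$ is globally generated.
\end{lemma}

\begin{proof}
The group $\NS(S)$ has rank two. The pullback to $E\times E'$ of a line bundle on $S$ is invariant under $\Gamma$, so its degree on $E$ is divisible by $k$. Since $e^{\perp}=\Z e$, we get $\NS(S)=\Z e\oplus\Z h$.

A nonzero effective class $ie+jh$ is nef, so $j\ge0$ and $j(ik+jd)\ge0$. If $j=0$ then $i>0$. If $j=1$ then $i\ge0$, because $k>d$. Hence neither $e$ nor $h$ is a sum of two nonzero effective classes.

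The effective classes of square zero are the multiples of $e$ and of $kh-de$, and their degree with respect to $h$ is at least $k$. Since $h^2\ge12$, global generation follows from Reider's theorem \cite{reider}.
\end{proof}

Let $M(\xi,\chi)$ denote the moduli space of $h$-stable pure one-dimensional sheaves on $S$ with first Chern class $\xi$ and Euler characteristic $\chi$. Consider
\[ M=M(e+h,1),\qquad M_1=M(e,1),\qquad M_2=M(h,0). \]
In each case semistability implies stability, because $\chi=1$ or because the support is integral. These spaces are therefore smooth and projective, of dimension $\xi^2+2$. The points of $M_1$ are the line bundles of degree one on translates of $E$.

Let $\Phi$ be the Fourier--Mukai transform, and put
\[ \mathfrak a(F)=(\det F,\det\Phi(F))\in\Pic(S)\times\Pic(\widehat S). \]
This invariant is additive in exact sequences, and on $M$ it gives the Albanese map. By Yoshioka's theorem \cite[Theorems~0.1 and 0.2]{yoshioka}, a fiber
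\[ X=\{F\in M\mid\mathfrak a(F)=(L,L')\} \]
is an irreducible symplectic manifold of generalized Kummer type, of dimension $(e+h)^2-2=4d$. Taking supports gives a surjective morphism $X\to|L|=\proj^{2d}$. By Matsushita's theorem \cite{matsushita}, every irreducible component of every fiber of this morphism is Lagrangian.

Define
\begin{align*}
Y&=\{(F_1,F_2)\in M_1\times M_2\mid\mathfrak a(F_1)+\mathfrak a(F_2)=(L,L')\},\\
Q&=\{(C_1,C_2)\mid C_1\text{ is a translate of }E,\ C_2\in|L-C_1|\}.
\end{align*}
The variety $Q$ is the bundle of lines in a vector bundle $V$ of rank $d$ over $S/E\cong E'$. Taking supports gives a morphism $Y\to Q$.

\begin{proposition}\label{prop.bundle}
The variety $Y$ is smooth of dimension $2d$, and $Y\to E'$ is a submersion. There is a $\proj^d$-bundle $P\to Y$ which embeds in $X$ as a coisotropic submanifold with leaf space $Y$. For the induced symplectic form, $Y\to Q$ is a Lagrangian fibration.
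\end{proposition}

\begin{proof}
The group $S\times\widehat S$ acts on $M_2$ by translations and tensor products. Translations act transitively on the possible values of $\det F_2$, since $h$ is ample. Tensor products fix $\det F_2$ and translate $\det\Phi(F_2)$, whose class is nondegenerate. So $\mathfrak a$ maps $M_2$ equivariantly onto a component of $\Pic(S)\times\Pic(\widehat S)$ on which the group acts transitively, and it is a submersion. Consequently $Y\to M_1$ is a surjective submersion and $\dim Y=2d$. The map $M_1\to E'$ is a submersion by homogeneity.

For $(F_1,F_2)\in Y$, the supports $C_1,C_2$ are distinct integral curves. Hence $\Hom(F_1,F_2)=\Hom(F_2,F_1)=0$, and $\dim\Ext^1(F_1,F_2)=e\cdot h=d+1$. Let $P\to Y$ be the $\proj^d$-bundle of nonsplit extensions
\[ 0\to F_2\to F\to F_1\to0. \]
A subsheaf of $F$ supported on $C_2$ lies in $F_2$. A subsheaf supported on $C_1$ maps isomorphically onto a proper subsheaf of $F_1$, because the extension does not split. In both cases its Euler characteristic is at most $0$, while $\chi(F)=1$. So $F$ is stable, and we get a morphism $j\colon P\to X$.

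The morphism $j$ is injective, because $F_2$ is the largest subsheaf of $F$ supported on $C_2$ and the $F_i$ are simple. It is an immersion, because the first order deformations of $F_2$ inside a fixed $F$ are given by $\Hom(F_2,F_1)=0$.

Every holomorphic form on $P$ comes from $Y$, so the kernel of $\sigma|_P$ contains $\Theta_{P/Y}$. This bundle has rank $d$, which is the codimension of $P$. Therefore $P$ is coisotropic with characteristic foliation $\Theta_{P/Y}$, and $\sigma|_P$ descends to a symplectic form on $Y$.

The fibers of $P\to Q$ lie in fibers of $X\to|L|$. Hence the fibers of $Y\to Q$ have dimension at most $d$. Since $\dim Q=d$, every component of $Y$ dominates $Q$, and the general fiber is Lagrangian.

It remains to prove that the fibers are connected. For general $(C_1,C_2)$, the curve $C_2$ is smooth by Lemma~\ref{lem.curves}. The fiber over this point is a torsor under the kernel of the homomorphism $J(C_1)\times J(C_2)\to S$ induced by the inclusions. This kernel is connected, because $H_1(C_2,\Z)\to H_1(S,\Z)$ is surjective by the Lefschetz theorem. It follows that $Y$ is connected and, by Stein factorization, that all the fibers are connected.
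\end{proof}

We denote by $r\colon P\to Q$ the composite map.

\begin{lemma}\label{lem.embedding}
The morphism $g\colon B\to E'$ lifts to a closed embedding $B\subset Q$ transversal to $r$.
\end{lemma}

\begin{proof}
Choose a line bundle $N$ on $B$ so ample that the global sections of $g^*V\otimes N$ surject onto the sections over every subscheme of length two. Since $d>2$, a general section vanishes nowhere and defines a lifting $B\to Q$ of $g$.

If $g$ contracts a subscheme of length two, then its contraction by the lifting imposes $d-1\ge5$ conditions on the section. Subschemes of length two of $B$ depend on four parameters, so a general lifting is an embedding.

As the section varies, the image of any given point of $B$ moves submersively in its fiber of $Q\to E'$. Since $P\to E'$ is a submersion, the universal lifting is transversal to $r$. By Sard's theorem, so is a general lifting.
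\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.unstable}]
Let $Z=r^{-1}(B)\subset P\subset X$. The inverse image of $B$ in $Y$ is a coisotropic submanifold, because $Y\to Q$ is a Lagrangian fibration. Since $Y$ is the symplectic reduction of $P$, the submanifold $Z$ is coisotropic in $X$.

Let $E'$ vary in an algebraic family $E'_t$ whose Kodaira--Spencer class $\kappa\in H^1(E',\Theta_{E'})$ at $t=0$ is nonzero, and keep $E$ fixed. Near $t=0$ the subgroup $\Gamma$, the polarization and the line bundles $L,L'$ extend. The curves of classes $e$ and $h$ remain integral, since the relative cycle spaces are proper. The relative moduli spaces of stable sheaves are smooth over the base; see \cite[Section~5]{yoshioka}. Thus, over a small disc $\Delta$, the constructions above give smooth families and morphisms
\[ \sQ\xleftarrow{\ r\ }\sP\xrightarrow{\ j\ }\sX, \]
with central fibers $Q$, $P$, $X$ and with $j$ a closed embedding.

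Each $Q_t$ is a projective bundle over a curve, so all its even integral cohomology is algebraic. The parallel transport of $[B]$ is therefore algebraic on $Q_t$. By transversality $[Z]=j_*r^*[B]$, and this proves (1).

Suppose that $Z$ extends to first order in $\sX$. We have $\sN_{P|X}\cong\Omega^1_{P/Y}$, and $Z$ is a union of fibers of the projective bundle $P\to Y$. Hence $H^0(Z,\sN_{P|X}|_Z)=0$, and the map
\[ H^1(Z,\sN_{Z|P})\to H^1(Z,\sN_{Z|X}) \]
is injective. It sends the obstruction to extending $Z$ in $\sP$ to the obstruction to extending $Z$ in $\sX$. So $Z$ extends to first order in $\sP$, and by Lemma~\ref{lem.pullback} the surface $B$ extends to first order in $\sQ$.

This first order deformation of $B$ is abstractly trivial, because $H^1(B,\Theta_B)=0$. It maps to the deformation of $E'$ with class $\kappa$ by a morphism extending $g$. Therefore $g^*\kappa=0$ in $H^1(B,g^*\Theta_{E'})\cong H^1(B,\Oh_B)$. But $g$ is a surjective morphism of projective manifolds, so $g^*\colon H^1(E',\Oh_{E'})\to H^1(B,\Oh_B)$ is injective. This contradicts $\kappa\ne0$ and proves (2).
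\end{proof}

\end{document}
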